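\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,stmaryrd,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bE}{\mathbf E}
\newcommand{\bH}{\mathbf H}
\newcommand{\bN}{\mathbf N}
\newcommand{\tN}{\widetilde{\mathbf N}}
\newcommand{\bp}{\mathbf p}
\newcommand{\bh}{\mathbf h}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\sM}{\mathscr M}
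\newcommand{\fF}{\mathfrak F}
\newcommand{\rI}{\mathrm I}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\title[Content bounds for the fine strata of minimizing currents]{Minkowski content bounds for all fine strata of minimizing integral currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We stratify the singular set of an $m$-dimensional area-minimizing integral current of arbitrary codimension by the symmetries of its non-flat tangent cones and of its fine blow-ups, so that the flat singular points are stratified too. For every $k\le m-2$ we bound the $k$-dimensional Minkowski content of the quantitative $k$-th stratum a priori, with no restriction on the density, and we deduce that the $k$-th stratum is countably $k$-rectifiable. For $k=m-2$ it follows that a compact set of singular points has finite content unless some blow-up along it is non-planar and has a multiple sheet. This contains the Hausdorff measure bound of Caldini and Skorobogatova, and it also applies to singular points whose density is far from the highest one. The main tool is a frequency which is almost monotone whether or not the excess decays.
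\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The interior singular set of an $m$-dimensional area-minimizing integral current has Hausdorff dimension at most $m-2$ \cite{Alm,DS1,DS2,DS3} and is countably $(m-2)$-rectifiable \cite{DSk1,DSk2,DMS,KW1,KW2,KW3,KW4}. Caldini and Skorobogatova \cite{CS} proved that, near a flat singular point of density $Q$, the flat singular points of density $Q$ have finite $\cH^{m-2}$ measure. We show that their bound is one consequence of an a priori estimate which holds in every dimension $k\le m-2$ and makes no reference to the density.

After a translation and a dilation, the following holds near any interior point.

\setcounter{theorem}{-1}
\begin{assumption}\label{a:main}
Let $m\ge2$, $n\ge\bar n\ge2$, $\kappa\in(0,1)$ and $\mathsf M\ge1$. The set $\Sigma\subset\R^{m+n}$ is a complete embedded $(m+\bar n)$-dimensional submanifold of class $C^{3,\kappa}$. For $x\in\Sigma\cap\bB_2$, the set $\Sigma\cap\bB_{10}$ lies in the graph over $x+T_x\Sigma$ of a function with $C^{3,\kappa}$ norm at most a small constant $\bar\eps(m,n,\kappa,\mathsf M)$. The $m$-dimensional integral current $T$ is area-minimizing in $\Sigma\cap\bB_{10}$ and has no boundary there, and $\|T\|(\bB_r(x))\le\mathsf Mr^m$ whenever $\bB_r(x)\subset\bB_{10}$.
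\end{assumption}

We write $\Theta(T,x)$ for the density and $T_{x,r}$, $\Sigma_{x,r}$ for the images of $T$, $\Sigma$ under $z\mapsto(z-x)/r$. A singular point is \emph{flat} if one of its tangent cones is supported in a plane, and $\fF_Q(T)$ is the set of flat singular points of density $Q$. At such a point the separation of the sheets is described by the \emph{fine blow-ups}. These are non-zero, average-free, homogeneous, Dir-minimizing $Q$-valued functions, and their common homogeneity is the \emph{singularity degree} $\rI(T,x)\ge1$; see Theorem \ref{t:fine}. The \emph{fine strata} are the sets
\[
\cS^k(T):=\left\{x\in\Sing(T):\begin{array}{l}\text{no non-flat tangent cone and no fine blow-up at $x$}\\ \text{is invariant along a $(k+1)$-dimensional subspace}\end{array}\right\}.
\]
Almgren's classical strata of dimension at most $m-2$ miss every flat point, whereas $\cS^{m-2}(T)=\Sing(T)$.

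The quantitative strata are defined by two intrinsic quantities. Let $\sM(x,r)$ be the class of nearly flat single-valued minimal graphs in $\Sigma_{x,r}$ specified in Section \ref{ss:graphs}. For $x\in\spt(T)\cap\bB_2$ and $0<r\le1$ put
\[
\bH(x,r):=\min_{M\in\sM(x,r)}\int_{\bB_1}\dist^2(z,M)\,d\|T_{x,r}\|,\qquad
\Delta(x,r):=r+\int_{\bB_2}|z^\perp|^2\,d\|T_{x,r}\|,
\]
where $\perp$ denotes the component normal to the current. A point $x$ is singular exactly when $\bH(x,r)>0$ for all $r$. Let $\tau=\tau(m,n,\kappa,\mathsf M)$ be the constant of Lemma \ref{l:split}, let $r_j:=\tau^j$ and $\rho:=\tau^3/2$, and set
\[
\bN_j(x):=\log\frac{\bH(x,r_j)}{\bH(x,r_{j+1})},\qquad
\Pi(x,r):=\Delta(x,r)+\left|\log\frac{\bH(x,\tau r)\,\bH(x,\tau^3r)}{\bH(x,\tau^2r)^2}\right|,
\]
with the value $+\infty$ if one of the heights vanishes. Thus $\bN_j$ is a doubling index, and $\Pi$ measures the failure of homogeneity.

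\begin{definition}\label{d:strata}
A pair $(x,j)$, with $j\ge1$, is \emph{$(k,\eps)$-symmetric} if there are orthonormal vectors $e_1,\dots,e_k$ and points $y_0=x,y_1,\dots,y_k\in\spt(T)$ such that
\[
|y_i-x-\rho r_je_i|<\eps r_j\quad(1\le i\le k),\qquad \Pi(y_i,r_j)<\eps\quad(0\le i\le k).
\]
We let $\cD_\Lambda(T)$ be the set of $x\in\Sing(T)\cap\bB_1$ with $\bN_j(x)\le\Lambda$ for all $j\ge1$. We let $\cS^k_\eps(T)$ be the set of $x\in\cD_{1/\eps}(T)$ such that no pair $(x,j)$ is $(k+1,\eps)$-symmetric.
\end{definition}

\begin{theorem}\label{t:main}
Let $T$ and $\Sigma$ satisfy Assumption \ref{a:main}, and let $0\le k\le m-2$ and $\eps\in(0,1)$. There is $C=C(m,n,\kappa,\mathsf M,\eps)$ such that $S=\cS^k_\eps(T)$ satisfies
\begin{equation}\label{e:content}
\big|\bB_r\big(S\cap\bB_R(x)\big)\big|\le C\,R^k\,r^{m+n-k}\qquad\text{for all $x$ and all $0<r\le R\le1$.}
\end{equation}
Moreover $\cS^k_\eps(T)$ is $k$-rectifiable, and $\cS^k(T)\cap\bB_1\subset\bigcup_{\eps>0}\cS^k_\eps(T)$. In particular every fine stratum $\cS^k(T)$ is countably $k$-rectifiable.
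\end{theorem}

For $k=m-2$ the theorem leaves a single obstruction to a measure bound. We say that $T$ \emph{collapses along} $S\subset\Sing(T)$ if some limit of currents $T_{x_l,s_l}$, with $x_l\in S$ and $s_l\to0$, is regular at the origin and is not supported in a plane. By Allard's theorem \cite{All}, the sheet of the limit through the origin then has multiplicity at least two.

\begin{theorem}\label{t:collapse}
Let $T$ and $\Sigma$ satisfy Assumption \ref{a:main}.
\begin{itemize}
\item[(i)] The set $\cD_\Lambda(T)$ satisfies \eqref{e:content} with $k=m-2$ and $C=C(m,n,\kappa,\mathsf M,\Lambda)$.
\item[(ii)] If $S\subset\Sing(T)\cap\bB_1$ is compact and $T$ does not collapse along $S$, then $S\subset\cD_\Lambda(T)$ for some $\Lambda$. Hence $S$ has finite $(m-2)$-dimensional upper Minkowski content.
\end{itemize}
\end{theorem}

Collapse can often be excluded by looking at one point. Let $\theta_*$ be the infimum of the densities of non-flat $m$-dimensional area-minimizing cones in $\R^{m+\bar n}$. Allard's theorem gives $\theta_*>1$, so that $\theta_Q:=\min\{Q+1,Q\theta_*\}>Q$.

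\begin{theorem}\label{t:density}
Let $T$ and $\Sigma$ satisfy Assumption \ref{a:main}. Let $p\in\spt(T)\cap\bB_1$, let $Q\ge2$ be an integer and let $\theta>Q-1$. Suppose that
\begin{itemize}
\item[(a)] either $\Theta(T,p)<\theta_Q$,
\item[(b)] or every tangent cone at $p$ has multiplicity less than $Q$ on its regular part and density less than $\theta_Q$ away from the origin.
\end{itemize}
Then $\Sing(T)\cap\{\Theta(T,\cdot)\ge\theta\}\cap\bB_\varrho(p)$ satisfies \eqref{e:content} with $k=m-2$, for some $\varrho>0$ and $C<\infty$. If $Q=2$, the same holds for all of $\Sing(T)\cap\bB_\varrho(p)$.
\end{theorem}

Case (a), with $p\in\fF_Q(T)$ and $\theta=Q$, contains the local bound of \cite{CS} and the Minkowski version asked for there. Case (b) puts no bound on $\Theta(T,p)$. For example, it controls the entire singular set near a point whose tangent cone is the cone over a nodal projective plane curve of any degree.

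It is also shown in \cite{CS} that the points of $\fF_Q(T)$ with degree below $1+1/Q$ are $\cH^{m-2}$-negligible. When the degree is not $1$, the case $k=m-3$ of Theorem \ref{t:main} gains a full dimension. Let $\mathbb D_Q$ be the set of fractions with denominator at most $Q$.

\begin{theorem}\label{t:degree}
Let $T$ and $\Sigma$ satisfy Assumption \ref{a:main}, with $m\ge3$. Then $\{x\in\fF_Q(T):\rI(T,x)\notin\mathbb D_Q\}$ is countably $(m-3)$-rectifiable. Suppose that $p\in\fF_Q(T)\cap\bB_1$, that $I_0\le\rI(T,p)$, and that $[I_0,\rI(T,p)]$ does not meet $\mathbb D_Q$. Then $\{x\in\fF_Q(T):\rI(T,x)\ge I_0\}$ satisfies \eqref{e:content} with $k=m-3$ in a neighborhood of $p$.
\end{theorem}

\begin{remark}
We do not prove that the whole singular set has locally finite $\cH^{m-2}$ measure, because collapse does occur. The variety $\{z(w^2-y^2(z-y)^2)=0\}\subset\mathbb C^3$ collapses along the line $\{w=0,\ z=y\}$. Our method gives no uniform control on the singular points that lie on a collapsing sheet.
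\end{remark}

\subsection{Previous literature}
Naber and Valtorta \cite{NV1,NV2} proved rectifiability and content bounds for the strata defined by tangent cones. Their method was adapted to the $Q$-points of Dir-minimizers in \cite{DMSV}, and to countably many pieces of the set of flat points of degree larger than $1$ in \cite{DSk2}. A bound on the Minkowski dimension of the singular points of highest density is in \cite{Sko}. Flat points of degree $1$ have been treated through conical excess decay \cite{DMS,KW2}, which is specific to $(m-2)$-dimensional spines. In Euclidean space, Krummel and Wickramasekera \cite{KW3,KW4} decompose the singular set locally into finitely many locally compact sets, each of locally finite $\cH^{m-2}$ measure. They also bound the Hausdorff dimension of the strata defined by tangent functions at branch points of rapid decay. The closest work to ours is \cite{CS}, where the lack of one monotone quantity valid at all scales is named as the obstacle to using \cite{NV1} at points of degree close to $1$.

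\subsection{Overview of the proof}
We construct such a quantity. At a scale where the excess $\bE$ is small, we linearize $T$ around a minimal graph (Section \ref{s:lin}). This shows that $\bN_j$ is monotone up to errors $\bE^\gamma$, which need not be summable. If $T$ is not nearly conical, these errors are paid for by the drop of a small power of $|\vartheta-Q|$, where $\vartheta$ is a mass ratio. If $T$ is nearly conical, then $\bN_j$ is tiny and we truncate it to zero (Section \ref{s:mono}). Section \ref{s:doubling} derives a uniform doubling bound from the absence of collapse. Section \ref{s:cover} contains a covering argument, and Section \ref{s:proofs} completes the proofs.

Several ideas come from elsewhere. Measuring the height from minimal graphs, and the subharmonicity in Lemma \ref{l:basic}(iii), follow Brena, De Lellis and Franceschini \cite{BDF}. Correcting a frequency-type quotient by a small power recalls the control functions of Kurdyka, Mostowski and Parusi\'nski \cite{KMP}. Polynomial weights in the frequency appear in \cite{Kuk}. Lemma \ref{l:split} is a form of the splitting-before-tilting principle of \cite{DS2}, and Section \ref{s:cover} is a variant of the covering scheme of \cite{NV1}.

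\section{Setup and preliminary results}

Constants $c,C>0$ depend on $m,n,\kappa,\mathsf M$ and on the parameters of the statement in which they occur. We write $\bB$ for ambient balls, $B$ for balls in $\R^m$, $\bC$ for the cylinders over the latter, and $\bp$ for the projection onto $\R^m$. In compactness arguments both $T$ and $\Sigma$ may vary along the sequence, and we pass to subsequences and rotate coordinates without comment. Rescaled currents converge together with their varifolds and supports, and rescaled manifolds converge in $C^3$. If the radii tend to zero, the limit is an entire area-minimizing current in $\R^{m+\bar n}$ which satisfies Assumption \ref{a:main}.

\subsection{Results that we quote}
For a $Q$-valued function $v=\sum_i\cur{v_i}$ we write $\bar v$ for its average and $|v|^2=\sum_i|v_i|^2$. Its average-free part is $\sum_i\cur{v_i-\bar v}$. Quadratic expressions are summed over the sheets.

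We use the following facts from \cite[Chapter 3 and Proposition 5.1]{DS0}. A Dir-minimizer $v$ is continuous, and $\Dir(v,B_{\sigma r})\le C\sigma^{m-2+2\alpha}\Dir(v,B_r)$ for some $\alpha=\alpha(m,Q)\in(0,1)$. Its average is harmonic and its average-free part $u$ is Dir-minimizing. On a ball, either $|u|\equiv0$ or $\{|u|=0\}$ has dimension at most $m-2$. Almgren's frequency of $u$ is determined by $|u|$, is monotone, and is constant only if $u$ is homogeneous. If $u$ is homogeneous, non-zero and invariant along an $(m-2)$-dimensional subspace, its degree lies in $\mathbb D_Q$.

It follows that if $|u|$ is homogeneous and invariant along a subspace $V$, then so is $u$. Indeed, $u$ is then homogeneous of the same degree about every point of $V$.

\begin{theorem}[{\cite[Proposition 3.2, Theorems 2.4 and 2.6]{DS1}}]\label{t:approx}
Let $R$ be an integral current with $\partial R=0$ and $\bp_\sharp R=Q\cur{B_{4r}}$ in $\bC_{4r}$. Let $\mathbf e_R=\bp_\sharp\|R\|-Q\cL^m$ and $E=\mathbf e_R(B_{4r})/|B_{4r}|$.
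\begin{itemize}
\item[(i)] Let $16^mE<\delta<1$, and let $K\subset B_{3r}$ be the set where the non-centered maximal function of $\mathbf e_R$ is less than $\delta$. Over $K$, the current $R$ agrees with the graph of a $Q$-valued function $f$ on $B_{3r}$ with $\Lip(f)\le C\delta^{1/2}$.
\item[(ii)] Let $R$ be area-minimizing in a nearly flat manifold whose second fundamental form is bounded by $\mathbf A$, and let $E'=E+r^2\mathbf A^2$ be small. There are a $Q$-valued function $f$ on $B_r$ and a set $K\subset B_r$ over which $R$ agrees with the graph of $f$, such that
\[
\Lip(f)\le CE'^{\gamma_1},\qquad |B_r\setminus K|+\|R\|\big(\bp^{-1}(B_r\setminus K)\big)\le CE'^{1+\gamma_1}r^m .
\]
Here $\gamma_1=\gamma_1(m,n,Q)\in(0,1/2]$.
\item[(iii)] If also $\mathbf A=0$, then $\int_{B_r}(|Df|-|Dw|)^2=o(E)r^m$ as $E\to0$, for some Dir-minimizer $w$.
\end{itemize}
\end{theorem}

\begin{theorem}[{\cite[Sections 6 and 7]{DS3}, \cite[Section 2]{DSk1}}]\label{t:fine}
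Let $x\in\fF_Q(T)$, $s_l\to0$ and $T_{x,s_l}\to Q\cur{\pi}$. Along a subsequence there are radii $\bar s_l\in[s_l,2s_l]$, numbers $\bh_l>0$, center manifolds $\mathcal M_l\subset\Sigma_{x,\bar s_l}$ converging to $\pi$ in $C^3$, and Lipschitz $Q$-valued normal fields $N_l$ on geodesic balls $\mathcal B_{3/2}\subset\mathcal M_l$, whose centers tend to $0$, with the following properties.
\begin{itemize}
\item $\|N_l\|_\infty+\Lip(N_l)\to0$ and $\|N_l\|_{W^{1,2}}\le C(T,x)\,\bh_l$.
\item Over $\mathcal B_{3/2}$, the difference between $T_{x,\bar s_l}$ and the graph of $N_l$ has mass $o(\bh_l^2)$.
\item $N_l/\bh_l$ converges in $L^2$ to a non-zero average-free Dir-minimizer $u^*$, called a fine blow-up.
\end{itemize}
All fine blow-ups at $x$ are homogeneous of the same degree $\rI(T,x)\ge1$. If $\rI(T,x)>1$, the tangent cone at $x$ is unique.
\end{theorem}

For a measure $\mu$ put $\beta^2_\mu(z,t):=\inf_Lt^{-k-2}\int_{\bB_t(z)}\dist^2(\cdot,L)\,d\mu$, where $L$ ranges over affine $k$-planes.

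\begin{theorem}[{\cite[Theorem 3.4]{NV1}, \cite{AT}}]\label{t:reif}
There are dimensional constants $\delta_0,D_1>0$ such that the following holds. Let $\mu=\sum_z\varrho_z^k\delta_z$, where the balls $\bB_{\varrho_z}(z)\subset\bB_2$ are disjoint. If
\[
\int_{\bB_r(y)}\int_0^r\beta_\mu^2(z,t)\frac{dt}t\,d\mu(z)\le\delta_0r^k\qquad\text{whenever }\bB_r(y)\subset\bB_2,
\]
then $\mu(\bB_1)\le D_1$.

If instead $\mu=\cH^k\res S$ is finite, $S$ is Borel, and $\int_0^1\beta_\mu^2(z,t)\frac{dt}t<\infty$ for $\mu$-a.e.\ $z$, then $S$ is $k$-rectifiable.
\end{theorem}

\subsection{Minimal graphs}\label{ss:graphs}
Given an $m$-plane $\pi\subset T_x\Sigma$, choose orthonormal coordinates with $\pi=\R^m$ and $T_x\Sigma=\R^m\times\R^{\bar n}$. Then $\Sigma_{x,r}$ is the graph of a function $\Psi(\xi,\eta)$, and $\delta:=\|\Psi\|_{C^{3,\kappa}}\le C\bar\eps r$ on the ball of radius $4$. Write $\gr\varphi$ for the set of points $(\xi,\varphi(\xi),\Psi(\xi,\varphi(\xi)))$. It is minimal in $\Sigma_{x,r}$ if and only if
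\[
a^{ij}(\xi,\varphi,D\varphi)D_{ij}\varphi=F(\xi,\varphi,D\varphi),
\]
where $a^{ij}$ is the inverse of the induced metric and $\|F\|_{C^{1,\kappa}}\le C\delta$.

Fix a small $c_0>0$ and let $1/3\le s\le2$. By the Schauder estimates and a fixed point argument, boundary data $\psi$ with $\|\psi\|_{C^{2,1}(B_s)}\le c_0$ are attained by a solution with $\|\varphi\|_{C^{2,1/2}(B_s)}\le C(\|\psi\|_{C^{2,1}}+\delta)$. Any solution with small $C^2$ norm satisfies the interior estimate
\begin{equation}\label{e:schauder}
\|\varphi\|_{C^3(B_{s'})}\le C(s,s')\big(\|\varphi\|_{C^0(B_s)}+\delta\big)\qquad(s'<s).
\end{equation}
Let $\langle\cL\varphi,\zeta\rangle$ be the derivative of the area of $\gr\varphi$ in the direction $\zeta$. Expanding the area integrand gives
\begin{equation}\label{e:L}
\Big|\langle\cL\varphi-\cL\varphi',\zeta\rangle-\int D(\varphi-\varphi'):D\zeta\Big|\le C\big(\delta+\|\varphi\|_{C^1}+\|\varphi'\|_{C^1}\big)\|\varphi-\varphi'\|_{W^{1,2}}\|\zeta\|_{W^{1,2}}.
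\end{equation}
Hence small solutions are unique, and they depend continuously on $\psi$ and $\Psi$.

We let $\sM(x,r)$ consist of these solutions for $s=2$, all $\pi\subset T_x\Sigma$ and all $\|\psi\|_{C^{2,1}(B_2)}\le c_0$. The set of parameters is compact, and spheres are negligible for $\|T\|$. Therefore the minimum in $\bH$ is attained, and \emph{$\bH$ is continuous under convergence of the rescaled currents and manifolds}. We denote by $M_\pi$ the solution with $\psi=0$. Its $C^2$ norm is at most $Cr$.

\subsection{Excess and mass ratio}
Let $\phi(z):=(4-|z|^2)_+$ and $c_m^{-1}:=\int_{\R^m}\phi$, and define
\[
\bE(x,r):=r+\min_{\pi\subset T_x\Sigma}\int\phi\,\dist^2(\cdot,\pi)\,d\|T_{x,r}\|,\qquad
\vartheta(x,r):=r+c_m\int\phi\,d\|T_{x,r}\| .
\]
Comparison with $M_\pi$ gives $\bH\le C\bE$.

\begin{lemma}\label{l:basic}
Let $x\in\spt(T)\cap\bB_2$ and $r,s\in(0,1]$.
\begin{itemize}
\item[(i)] $c\,\Delta\le r\partial_r\vartheta\le C\Delta$.
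\item[(ii)] $\bE(x,r)\le C(s)\big(\bE(x,sr)+\Delta(x,r)\big)$.
\item[(iii)] Let $f=\dist^2(\cdot,M)$ with $M\in\sM(x,r)$, or let $f=\dist^2(\cdot,P)+r^2$ with $P$ an affine $m$-plane. Then $f\le C\int_{\bB_1}f\,d\|T_{x,r}\|$ on $\spt(T_{x,r})\cap\bB_{9/10}$.
\item[(iv)] $\bE(x,r)\le Cr+C\int_{\bB_2}\dist^2(\cdot,P)\,d\|T_{x,r}\|$ for every affine $m$-plane $P$. In particular $\bE(y,sr)\le C(s)\bE(x,r)$ if $s\le1/4$ and $|y-x|\le r/2$.
\end{itemize}
\end{lemma}

\begin{proof}
The mean curvature $H$ of $T_{x,r}$ in $\R^{m+n}$ is normal to $\Sigma_{x,r}$, and $|H|\le C\bar\eps r$. The first variation along $\phi z$ gives
\[
r\partial_r\vartheta=r+c_m\int_{\bB_2}\big(2|z^\perp|^2+\phi\,z\cdot H\big)\,d\|T_{x,r}\|,
\]
which proves (i). Next fix $\pi$, let $\hat z$ be the projection of $z$ onto $\pi^\perp$, and put $G(r)=\int\phi|\hat z|^2d\|T_{x,r}\|$. The first variation along $\phi|\hat z|^2z$ gives
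\[
rG'=\int_{\bB_2}\big(2|\hat z|^2|z^\perp|^2-2\phi\,\hat z\cdot z^\perp+\phi|\hat z|^2z\cdot H\big)\,d\|T_{x,r}\|\le C(G+\Delta).
\]
Gronwall's inequality proves (ii).

For (iii), let $z'$ be the point of $M$ nearest to $z$, and put $\nu=z-z'$ and $d=|\nu|$. The Hessian of $d^2/2$ has the eigenvalue $1$ with multiplicity $n$. Its other eigenvalues are $-k_i/(1-k_i)$, where the $k_i$ are the eigenvalues of $A_M\cdot\nu$. Its trace on any $m$-plane is therefore at least $-H_M\cdot\nu-Cd^2$. Both $z$ and $z'$ lie in $\Sigma_{x,r}$, and both $H$ and $H_M$ are normal to it, so $|H\cdot\nu|+|H_M\cdot\nu|\le Cd^2$. Thus the Laplacian of $f$ on $T_{x,r}$ is at least $-Cf$ in the weak sense. For a plane the same holds by convexity. The mean value inequality \cite{MS} gives (iii).

For (iv), use (iii) at $z=0$ to translate $P$ to the origin, and then project it to $T_x\Sigma$.
\end{proof}

\section{Linearization around minimal graphs}\label{s:lin}

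In the next statement the height $h$ may be far smaller than the curvature of $M$.

\begin{proposition}\label{p:lin}
There is $\gamma\in(0,1/4)$ such that for every $C_0$ there are $\eps_0,C>0$ with the following property. Suppose that $\bE:=\bE(x,r)\le\eps_0$, that $M\in\sM(x,r)$ and $h>0$, and that
\[
\int_{\bB_1}\dist^2(\cdot,M)\,d\|T_{x,r}\|\le h^2\le C_0\bE .
\]
Use coordinates in which the optimal plane for $\bE$ is $\pi=\R^m$. Then $M=\gr\varphi$ over $B_{4/5}$, with $\|\varphi\|_{C^3}\le C\bE^{1/2}$. Moreover there are an integer $1\le Q\le C$, a Borel set $K\subset B_{1/2}$ and a Lipschitz map $v:B_{1/2}\to\mathcal A_Q(\R^{\bar n})$, with average-free part $u$, such that the following hold.
\begin{itemize}
\item[(a)] $|v|\le C$, $\Dir(v)\le C$ and $h\Lip(v)\le C\bE^\gamma$. Over $K$, the current $T_{x,r}\res\bB_{9/10}$ coincides with $\gr(\varphi+hv)$. Its mass over $B_{1/2}\setminus K$ and the measure $|B_{1/2}\setminus K|$ are at most $C\bE^{2\gamma}h^2$.
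\item[(b)] For $w\in\{v,u\}$, and for Lipschitz functions $\chi$ and vector fields $Y$ supported in $B_{1/4}$,
\begin{align*}
\Big|\int\chi|Dw|^2+w\cdot D_{\nabla\chi}w\Big|&\le C\bE^\gamma\Lip(\chi),\\
\Big|\int|Dw|^2\dv Y-2\,Dw^TDw:DY\Big|&\le C\bE^\gamma\Lip(Y).
\end{align*}
\item[(c)] Let $y\in\spt(T)\cap\bB_{r/16}(x)$, $\xi_y:=\bp((y-x)/r)$ and $0<s_0\le s\le1/16$. If $\bE$ is small in terms of $s_0$, then
\[
\Big|h^{-2}\bH(y,sr)-s^{-m-2}\int_{B_s(\xi_y)}|u|^2\Big|\le C(s_0)\bE^\gamma .
\]
\item[(d)] Along any sequence with $\bE\to0$, the maps $v$ subconverge in $L^2(B_{1/4})$ to a Dir-minimizer.
\end{itemize}
\end{proposition}

The \emph{coarse linearization} is the one with $M=M_\pi$ and $h^2=C\bE$. When $\bH(x,r)>0$, the \emph{fine linearization} is the one with the optimal $M$ and $h^2=\bH(x,r)$.

\begin{proof}
\step{Step 1: flattening $M$.}
By Lemma \ref{l:basic}(iii), the support of $T_{x,r}$ in $\bB_{9/10}$ lies within $C\bE^{1/2}$ of $\pi$ and within $Ch$ of $M$. By compactness and the constancy theorem, this part of the current projects onto $Q\cur{B_{7/8}}$ over $B_{7/8}$, with $Q\ge1$ for a suitable orientation $\vec\pi$. So $B_{7/8}$ lies within $C\bE^{1/2}$ of $M$, and \eqref{e:schauder} gives the bound on $\varphi$.

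On $\mathcal U=B_{4/5}\times\{|\eta|<1/10\}$ define
\[
\Phi(\xi,\eta):=\big(\xi,\varphi(\xi)+\eta,\Psi(\xi,\varphi(\xi)+\eta)\big).
\]
The pulled-back metric $g$ is within $C\bE^{1/2}$ of the Euclidean one in $C^2$. The current $R:=\Phi^{-1}_\sharp T_{x,r}$ is $g$-minimizing and is supported in $\{|\eta|\le Ch\}$. The plane $\{\eta=0\}$ is $g$-minimal. Norms without a subscript are Euclidean, and for a unit simple $m$-vector $\sigma$ we put $t:=|\sigma-\vec\pi|$.

Introduce the $m$-form $\omega:=\langle\vec\pi,\cdot\rangle_g/|\vec\pi|_g$ and the $1$-homogeneous integrands
\[
G(z,\sigma):=|\sigma|_g-\omega(\sigma),\qquad G_0(\sigma):=|\sigma|-\langle\vec\pi,\sigma\rangle .
\]
Both vanish to second order at $\sigma=\vec\pi$, for every $z$. Hence for unit $\sigma$ we have $G_0=t^2/2$ and
\begin{equation}\label{e:G}
|G-G_0|+|\partial_zG|+t\,|\partial_\sigma(G-G_0)|\le C\bE^{1/2}t^2 .
\end{equation}
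The first variation of $\{\eta=0\}$ along $X$ is thus $\int\iota_Xd\omega$. By minimality, the coefficients of $d\eta^\alpha\wedge d\xi^1\wedge\dots\wedge d\xi^m$ in $d\omega$ vanish at $\eta=0$. The other terms of $d\omega$ have at least two factors $d\eta$, and $\|d\omega\|_{C^1}\le C\bE^{1/2}$. The components of $\sigma$ with $i$ vertical factors are $O(t^i)$. For $X=(Y,Z)\in\R^m\times\R^{\bar n}$ we obtain
\begin{equation}\label{e:domega}
|d\omega(X\wedge\sigma)|\le C\bE^{1/2}(|\eta|+t)(|Z|+t|Y|).
\end{equation}

This has two consequences. First, let $R_0$ be the restriction of $R$ to a smaller cylinder, and let $R'$ be compactly supported in $\mathcal U$ with $\partial R'=\partial R_0$. The cycle $R_0-R'$ projects to zero, so it bounds its own vertical homotopy to $\{\eta=0\}$. By \eqref{e:domega},
\[
|(R_0-R')(\omega)|\le C\bE^{1/2}\int|\eta|(|\eta|+t)\,d(\|R_0\|+\|R'\|).
\]
Minimality and \eqref{e:G} then give
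\begin{equation}\label{e:compare}
\int t^2d\|R_0\|\le(1+C\bE^{1/2})\int t^2d\|R'\|+C\bE^{1/2}\int|\eta|^2d(\|R_0\|+\|R'\|).
\end{equation}

Second, let $X=(Y(\xi),Z(\xi,\eta))$ be compactly supported in $\xi$. Under its flow, $\sigma$ has derivative $\dot\sigma=(\dv Y)\sigma+O(|D_\xi Z|+t|DX|)$. Since $R$ is $g$-stationary and has no boundary,
\[
\int\dv_RX\,d\|R\|=-\int\big[\partial_zG\cdot X+\partial_\sigma(G-G_0)\cdot\dot\sigma+d\omega(X\wedge\sigma)\big]d\|R\| .
\]
Homogeneity gives $\partial_\sigma(G-G_0)\cdot\sigma=G-G_0$. Therefore
\begin{equation}\label{e:var}
\Big|\int\dv_RX\,d\|R\|\Big|\le C\bE^{1/2}\int(|\eta|+t)\big[(|X|+|DX|)t+|Z|+|D_\xi Z|\big]d\|R\| .
\end{equation}

\step{Step 2: a Caccioppoli inequality.}
We claim that
\begin{equation}\label{e:cacc}
\mathcal E(\varrho):=\int_{\bC_\varrho(\xi_0)}t^2d\|R\|\le C\varrho^{m-2}h^2\qquad\text{if $\varrho\ge h$ and $B_{2\varrho}(\xi_0)\Subset B_{4/5}$.}
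\end{equation}
For $\varrho\le s<s'\le2\varrho$ let $F(\xi,\eta)=(\xi,\chi(\xi)\eta)$, where $0\le\chi\le1$, $\chi=0$ on $B_s(\xi_0)$, $\chi=1$ near $\partial B_{s'}(\xi_0)$, and $|D\chi|\le2/(s'-s)$. Apply \eqref{e:compare} with $R_0=R\res\bC_{s'}(\xi_0)$ and $R'=F_\sharp R_0$. Over $B_s(\xi_0)$ the current $R'$ is a horizontal disc. Over the annulus,
\[
G_0(DF\,\sigma)\le C|DF\,\sigma-\vec\pi|^2\le C(t^2+|D\chi|^2|\eta|^2).
\]
Since $R_0$ has mass at most $C\varrho^m$, we get $\mathcal E(s')\le C(\mathcal E(s')-\mathcal E(s))+C\varrho^mh^2(s'-s)^{-2}$. Filling the hole and iterating gives \eqref{e:cacc}.

\step{Step 3: proof of (a).}
Let $\ell:=h\bE^{-1/4}$, so that $h\le\ell\le C\bE^{1/4}$. Cover $B_{2/3}$ with discs $B_{\ell/2}(\xi_a)$ such that the discs $B_{8\ell}(\xi_a)$ have bounded overlap. Let $\pi_a$ be the affine tangent plane to $M$ at $z_a=\Phi(\xi_a,0)$. In $\bB_{6\ell}(z_a)$ the support of $T_{x,r}$ lies within $Ch\le C\bE^{1/4}\ell$ of $\pi_a$. On it, $D\Phi$ oscillates by at most $C\bE^{1/2}\ell\le Ch$, so $t$ and $|\vec T_{x,r}-\vec\pi_a|$ are comparable up to an additive error $Ch$.

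Let $E'_a$ be the quantity $E'$ of Theorem \ref{t:approx}(ii), for $T_{x,r}\res\bB_{5\ell}(z_a)$ in the cylinder of radius $4\ell$ over $\pi_a$. Then
\[
E_a'\le C\ell^{-m}\int_{\bC_{8\ell}(\xi_a)}t^2d\|R\|+Ch^2 .
\]
By \eqref{e:cacc}, $\max_aE_a'\le C\bE^{1/2}$ and $\sum_aE_a'\ell^m\le Ch^2$. Put $\lambda:=\bE^{\gamma_1/8}$. Summing the estimates of Theorem \ref{t:approx}(ii), we find that the measure
\[
\nu:=\bp_\sharp\big(\|R\|\res\{t>C\lambda^4\}\big)\quad\text{satisfies}\quad\nu(B_{2/3})\le C\lambda^4h^2 .
\]
Since $\mathbf e_R=\frac12\bp_\sharp(t^2\|R\|)$, we have $\mathbf e_R\le C\lambda^8\cL^m+4\nu$.

Apply Theorem \ref{t:approx}(i) to $R$ in $\bC_{2/3}$, with $\delta=\lambda^2$. It gives $K$ and $f$ with $\Lip(f)\le C\lambda$, and by truncation we may assume $|f|\le Ch$. The maximal inequality for $\nu$ gives $|B_{1/2}\setminus K|\le C\lambda^2h^2$. The mass of $R$ over this set is $Q|B_{1/2}\setminus K|+\mathbf e_R(B_{1/2}\setminus K)\le C\lambda^2h^2$. Together with \eqref{e:cacc} this proves (a) for $v:=f/h$, where $\gamma$ is defined by
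\[
\varsigma:=\lambda^{2/(m+2)}=\bE^\gamma .
\]

\step{Step 4: proof of (b).}
Insert $X=(0,\chi(\xi)\eta)$, $X=(Y,0)$ and $X=(0,h\zeta(\xi))$ in \eqref{e:var}. Replace $R$ by the graph of $f$ and expand in $Df$. In the second case the term of order zero is $Q\int\dv Y=0$. We obtain the two estimates of (b) for $v$, with $\lambda^2$ in place of $\bE^\gamma$, and
\begin{equation}\label{e:average}
\Big|\int D\bar v:D\zeta\Big|\le C\lambda^2\big(\|\zeta\|_{W^{1,2}}+h\Lip(\zeta)\big).
\end{equation}
Hence the mollification of $\bar v$ at scale $\varsigma$ has Laplacian at most $C\lambda^2\varsigma^{-m-1}=C\varsigma$ in absolute value. So there is a harmonic function $v_0$ with $\|\bar v-v_0\|_{L^2(B_{2/5})}\le C\varsigma$. Testing \eqref{e:average} with $\chi^2(\bar v-v_0)$, for a cut-off $\chi$, improves this to
\begin{equation}\label{e:harm}
\|\bar v-v_0\|_{W^{1,2}(B_{1/3})}\le C\varsigma .
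\end{equation}
Each integral in (b) for $v$ is the one for $u$ plus $Q$ times the one for $\bar v$. Both integrals vanish for $v_0$. This proves (b).

\step{Step 5: proof of (c).}
Let $\varphi'$ be the solution of the minimal surface system on $B_{1/3}$ with boundary data $\varphi+hv_0$. Using \eqref{e:L} with $\zeta=\varphi'-\varphi-hv_0$ gives $\|\zeta\|_{W^{1,2}}\le C\bE^{1/2}h$. By \eqref{e:schauder}, a rescaled piece of $\gr\varphi'$ belongs to $\sM(y,sr)$. Moreover
\[
\sum_i|\varphi+hv_i-\varphi'|^2=h^2|u|^2+Q|\varphi+h\bar v-\varphi'|^2 .
\]
So (a) and \eqref{e:harm} give the upper bound for $\bH(y,sr)$.

For the lower bound, let $M''$ attain $\bH(y,sr)\le C\bE$, and view it in the coordinates of $T_{x,r}$. The $1$-Lipschitz function $\dist(\cdot,M'')$ has $L^2$ norm at most $C\bE^{1/2}$ on the disc $B':=B_{s-C\bE}(\xi_y)\subset\pi$. Hence it is at most $C\bE^{1/(m+2)}$ there. Thus $M''$ is a graph over $B_{3s/2}(\xi_y)$ with bounded $C^2$ norm. By interpolation, its squared slope is at most $C\bE^{1/(m+2)}\le C\bE^\gamma$ on the $C\bE^{1/(m+2)}$-neighborhood of $B'$. Let $\xi\in B'\cap K$, and let $z_i$ and $z''$ be the points of $T_{x,r}$ and of $M''$ over $\xi$. The $z_i$ lie in $\bB_s((y-x)/r)$, and
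\[
\sum_i\dist^2(z_i,M'')\ge(1-C\bE^\gamma)\sum_i|z_i-z''|^2\ge(1-C\bE^\gamma)h^2|u(\xi)|^2 .
\]
Integrating and using $|u|\le C$ finishes the proof of (c).

\step{Step 6: proof of (d).}
By (a) we may assume that $Q$ is fixed and that the maps $v_l$ of the sequence converge to some $v$ in $L^2(B_{1/2})$. Let $w$ be a bounded $W^{1,2}$ map equal to $v$ outside $B_{1/4}$; by truncation, such competitors suffice. By Fatou's lemma there is $s\in(1/4,1/2)$ with the following properties along a subsequence. The traces of $v_l$ on $\partial B_s$ are bounded in $W^{1,2}$ and converge to that of $v$ in $L^2$. The slice of $R_l-\mathbf G_{h_lv_l}$ over $\partial B_s$ has mass $o(h_l^2)$, where $\mathbf G$ denotes the graph current.

Given $\eps>0$, Lipschitz approximation and interpolation \cite[Lemmas 4.5 and 4.6]{DS1} provide uniformly bounded maps $w_l$ with $w_l=v_l$ on $\partial B_s$ and
\[
\Lip(w_l)\le C\Lip(v_l)+C(\eps,w),\qquad\limsup_l\Dir(w_l,B_s)\le\Dir(w,B_s)+\eps .
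\]
Apply \eqref{e:compare}, with $R'$ the sum of $\mathbf G_{h_lw_l}$ and the cone over the slice. Since $\Lip(h_lw_l)\to0$, dividing by $h_l^2$ gives $\Dir(v,B_s)\le\Dir(w,B_s)+\eps$.
\end{proof}

We record an elementary inequality. Suppose a tangent plane is the graph of a linear map $P$ with $|P|\le1$, and let $a=(a',a'')\in\R^m\times\R^n$. Then
\begin{equation}\label{e:perp}
|a''-Pa'|\le2|a^\perp| .
\end{equation}

\section{An almost monotone frequency without excess decay}\label{s:mono}

We write $\bE_j,\bH_j,\Delta_j,\vartheta_j$ for the values at $(x,r_j)$, $j\ge1$, and put
\[
q_j:=\min\big\{1,(\Delta_j/\bE_j)^{1/2}\big\}.
\]
Note that $r_j\le\bE_jq_j^2$. By Lemma \ref{l:basic}(i),
\begin{equation}\label{e:drop}
c(\vartheta_j-\vartheta_{j+1})\le\Delta_j\le C(\vartheta_{j-1}-\vartheta_j),\qquad\sum_j\Delta_j\le C .
\end{equation}
In the coarse linearization at $(x,r_j)$, the sheets of the current over $K$ are graphs of functions which equal $(hv_i,0)$ up to an error $O(\bE_j)$ in value and gradient. Write $D_\xi$ for the derivative along the position vector $\xi$. Then \eqref{e:perp} with $a=z$ and Proposition \ref{p:lin}(a) give
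\begin{equation}\label{e:radial}
\|D_\xi u-u\|_{L^2(B_{1/4})}\le\|D_\xi v-v\|_{L^2(B_{1/4})}\le C(q_j+\bE_j^\gamma).
\end{equation}

\begin{lemma}\label{l:split}
There are $\tau\in(0,1/32]$ and $\eps_0,c>0$ such that the following holds. If $\bE_j\le\eps_0$, and either $\bE_{j+1}>\bE_j/2$ or $q_j\le c$, then $\bH_{j+1}\ge c\,\bE_j$.
\end{lemma}

\begin{proof}
For a given $\tau$, consider a sequence with $\bE_j\to0$ and $\bH_{j+1}/\bE_j\to0$. By Proposition \ref{p:lin}(c) and (d), the coarse linearizations converge to a Dir-minimizer whose average-free part vanishes on $B_\tau$, hence everywhere. The limit is thus $Q\cur{\bar v}$, with $\bar v$ harmonic and bounded independently of $\tau$. Apply Lemma \ref{l:basic}(iv) at scale $r_{j+1}$, with $P$ the tangent plane at $\xi=0$ to the graph of $h\bar v$. This gives $\limsup\bE_{j+1}/\bE_j\le C\tau$, with $C$ independent of $\tau$. We fix $\tau$ so that $C\tau<1/2$, which settles the first case.

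If also $q_j\to0$, then $r_j/\bE_j\to0$, and $\bar v$ is linear by \eqref{e:radial}. The same argument gives $\bE_{j+1}/\bE_j\to0$, which contradicts Lemma \ref{l:basic}(ii).
\end{proof}

From now on $\tau$ is fixed, and $x$ is a singular point.

\begin{lemma}\label{l:freq}
For every $\Lambda$ there are $\eps,c,C>0$ with the following property. Let $\bE:=\bE_j(x)\le\eps$, and consider a fine or coarse linearization at $(x,r_j)$ with $\bH_{j+1}(x)\ge e^{-\Lambda}h^2$. Let $y\in\spt(T)\cap\bB_{r_j/16}(x)$, and put $A:=\|D_{\xi-\xi_y}u-u\|_{L^2(B_\tau(\xi_y))}$. Then
\begin{equation}\label{e:Nsize}
|\bN_{j+1}(y)|+|\bN_{j+2}(y)|\le C(A+\bE^\gamma)\le C,
\end{equation}
and there is a number $I_y$ with $|I_y|\le C$ such that
\begin{equation}\label{e:pinch}
c\int_{B_{2\rho}(\xi_y)}|D_{\xi-\xi_y}u-I_yu|^2-C\bE^\gamma\le\bN_{j+1}(y)-\bN_{j+2}(y)\le C(A^2+\bE^\gamma).
\end{equation}
\end{lemma}

\begin{proof}
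We have $\int_{B_{\tau^3}(\xi_y)}|u|^2\ge c(\Lambda)$. Otherwise Proposition \ref{p:lin}(c) and (d) would yield an average-free Dir-minimizer that vanishes on a ball but not on $B_\tau$. Translate so that $\xi_y=0$. For $s\in[\tau^3,\tau]$ put $\chi=(s^2-|\xi|^2)_+$ and
\[
H=\int_{B_s}|u|^2,\quad \mathsf D=\int\chi|Du|^2,\quad J=\frac1H\int_{B_s}u\cdot D_\xi u,\quad W=\frac1H\int_{B_s}|D_\xi u-Ju|^2 .
\]
Then $sH'=(m+2J)H$. Proposition \ref{p:lin}(b), used with $\chi$ and with $Y=\chi\xi$, gives
\[
\mathsf D=2JH+O(\bE^\gamma),\qquad s\mathsf D'=m\mathsf D+4(W+J^2)H+O(\bE^\gamma).
\]
Hence $I:=\mathsf D/(2H)$ satisfies $I=J+O(\bE^\gamma)$ and $sI'=2W+O(\bE^\gamma)$. By Proposition \ref{p:lin}(c),
\[
\bN_{j+i}(y)=2\int_{\tau^{i+1}}^{\tau^i}(J-1)\frac{ds}s+O(\bE^\gamma)\qquad(i=1,2),
\]
and therefore
\[
\bN_{j+1}(y)-\bN_{j+2}(y)=4\int_{\tau^2}^\tau\int_{\tau s}^sW(s')\frac{ds'}{s'}\frac{ds}s+O(\bE^\gamma).
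\]
Since $W+(J-1)^2\le A^2/H$, the upper bounds follow. For the lower bound, take $I_y=J(s)$ at a radius $s$ where $W$ is least.
\end{proof}

If $\bE_j\le\eps_0$ and $q_j\le c$, then Lemma \ref{l:split} allows us to use the coarse linearization in Lemma \ref{l:freq}. With \eqref{e:radial} we get
\begin{equation}\label{e:conical}
|\bN_{j+1}|+|\bN_{j+2}|\le C(q_j+\bE_j^\gamma),\qquad\bN_{j+1}-\bN_{j+2}\le C(q_j^2+\bE_j^\gamma).
\end{equation}

The next estimate replaces excess decay. Put
\[
b:=\frac\gamma6,\qquad p_j:=\frac{\bE_j^{\,b}\,q_j^2}{q_j+\bE_j^\gamma}.
\]
When $\bE_j\le1$ we have
\begin{equation}\label{e:p}
q_j^2\le2p_j\quad\text{if }q_j\le\bE_j^b,\qquad\quad\bE_j^bq_j\le2p_j\quad\text{if }q_j\ge\bE_j^\gamma .
\end{equation}

\begin{lemma}\label{l:sum}
$\sum_{j\ge1}p_j\le C$.
\end{lemma}

\begin{proof}
If $\bE_j>\eps_0$, then $p_j\le C\Delta_j$ and \eqref{e:drop} applies. Otherwise consider the coarse linearization, with its multiplicity $Q$. Let $s=2\tau$ and $\chi=(s^2-|\xi|^2)_+$. On a sheet $z=(\xi,f(\xi))$ we have $(s^2-|z|^2)_+=\chi-|f|^2\mathbf 1_{B_s}$, except on a shell of measure $O(\bE_j)$, where the error is $O(\bE_j)$. Expanding the Jacobian and then using Proposition \ref{p:lin}(b), we find
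\begin{align*}
\int(s^2-|z|^2)_+d\|T_{x,r_j}\|-Q\int\chi&=h^2\Big(\frac12\int\chi|Dv|^2-\int_{B_s}|v|^2\Big)+O(\bE_j^{1+\gamma})\\
&=h^2\int_{B_s}v\cdot(D_\xi v-v)+O(\bE_j^{1+\gamma}).
\end{align*}
By \eqref{e:radial}, $|\vartheta_{j+1}-Q|\le C\bE_j(q_j+\bE_j^\gamma)$. With \eqref{e:drop} this gives
\begin{equation}\label{e:loj}
|\vartheta_j-Q|\le C\bE_j(q_j+\bE_j^\gamma)+C\Delta_j .
\end{equation}
Let $\Gamma_Q(t):=\sgn(t-Q)|t-Q|^{b/2}$. Since $\vartheta_{j-1}\ge\vartheta_j+c\Delta_j$,
\[
\Gamma_Q(\vartheta_{j-1})-\Gamma_Q(\vartheta_j)\ge c\,\Delta_j\big(|\vartheta_j-Q|+\Delta_j\big)^{b/2-1}.
\]
If $\Delta_j\le\bE_j$, then by \eqref{e:loj} the right side is at least $c\bE_j^{b/2}q_j^2(q_j+\bE_j^\gamma)^{b/2-1}\ge cp_j$. If $\Delta_j>\bE_j$, it is at least $c\Delta_j^{b/2}\ge cp_j$. For each of the boundedly many values of $Q$, the sequence $\Gamma_Q(\vartheta_j)$ is bounded and monotone. The lemma follows.
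\end{proof}

We define the \emph{truncated frequency} by
\[
\tN_j:=\sgn(\bN_j)\,\big(|\bN_j|-\bH_j^{2b}\big)_+ .
\]

\begin{proposition}\label{p:mono}
For every $\Lambda$ there are $\eps(\Lambda),C>0$ such that, if $\bN_j\le\Lambda$ and $\bE_j\le\eps(\Lambda)$, then:
\begin{itemize}
\item[(i)] $\tN_{j+1}=\tN_{j+2}=0$ whenever $q_j\le\bE_j^{4b}$;
\item[(ii)] $\tN_{j+2}\le\tN_{j+1}+C\bE_j^bp_j$;
\item[(iii)] $\bN_{j+1}-\bN_{j+2}\le|\tN_{j+1}-\tN_{j+2}|+C(p_j+\bE_j^\gamma)$.
\end{itemize}
\end{proposition}

\begin{proof}
If $q_j\le\bE_j^{4b}$, then $|\bN_{j+1}|+|\bN_{j+2}|\le C\bE_j^{4b}$ by \eqref{e:conical}. Also $\bH_{j+1}\ge c\bE_j$ by Lemma \ref{l:split}, and hence $\bH_{j+2}\ge c\bE_j$. This proves (i).

For (ii) we may therefore assume $q_j>\bE_j^{4b}$. Lemma \ref{l:freq}, for the fine linearization, gives $\bN_{j+2}\le\bN_{j+1}+C\bE_j^{6b}$. Moreover $|\bN_{j+1}|\le Cq_j$, by \eqref{e:conical} if $q_j\le c$ and by \eqref{e:Nsize} otherwise. Hence
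\[
|\bH_{j+1}^{2b}-\bH_{j+2}^{2b}|\le C\bE_j^{2b}|\bN_{j+1}|\le C\bE_j^{2b}q_j .
\]
The function $\sgn(t)(|t|-s)_+$ is non-decreasing in $t$ and $1$-Lipschitz in each variable. So $\tN_{j+2}-\tN_{j+1}\le C\bE_j^{2b}q_j$, and \eqref{e:p} gives (ii).

If $q_j\le\bE_j^b$, then (iii) follows from \eqref{e:conical} and \eqref{e:p}. Otherwise $|\bN_{j+i}-\tN_{j+i}|\le C\bE_j^{2b}\le Cp_j$ for $i=1,2$.
\end{proof}

\begin{corollary}\label{c:prop}
For every $\Lambda$ there are $\eps'(\Lambda),C>0$ such that the following holds. If $\bN_i\le\Lambda$ and $\bE_j\le\eps\le\eps'(\Lambda)$ for $i\le j\le i'$, then
\[
\bN_j\le\bN_{i+1}+C\eps^b\le C\qquad\text{for }i<j\le i'+2 .
\]
\end{corollary}

\begin{proof}
By \eqref{e:Nsize}, $\bN_{i+1}\le C(\Lambda)$. Let $\Lambda':=\max\{\Lambda,C(\Lambda)+1\}$. As long as the indices $\bN_j$ stay below $\Lambda'$, we can sum Proposition \ref{p:mono}(ii) and use Lemma \ref{l:sum}. This bounds the next index by $\bN_{i+1}+C(\Lambda')\eps^b$, which is below $\Lambda'$ if $\eps'$ is small.
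\end{proof}

\section{Doubling and collapse}\label{s:doubling}

We first relate $\bH$ to the fine blow-ups. This is the only place where center manifolds enter.

\begin{lemma}\label{l:fine}
Let $x\in\fF_Q(T)$, $s_l\to0$ and $T_{x,s_l}\to Q\cur\pi$. Along a subsequence there are a fine blow-up $u^*$ and numbers $h_l>0$ such that
\[
h_l^{-2}\,\bH(y_l,\sigma s_l)\to\sigma^{-m-2}\int_{B_\sigma(\xi)}|u^*|^2
\]
whenever $0<\sigma\le1$, $y_l\in\spt(T)$ and $(y_l-x)/s_l\to\xi\in B_1$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{t:fine} to the radii $64s_l$, and write $\mathcal M_l=\gr\psi_l$ over $\pi$. Let $\varphi_l$ solve the minimal surface system on $B_1$ with boundary data $\psi_l$, and put $\zeta=\psi_l-\varphi_l$. In this proof constants may depend on $T$ and $x$.

Define $\Phi$, $R$ and $t$ as in Step 1 of Proposition \ref{p:lin}, with $\psi_l$ in place of $\varphi$. Theorem \ref{t:fine} gives $\int_{\bC_1}(t^2+|\eta|^2)\,d\|R\|\le C\bh_l^2$. The first variation of $R$ along $(0,\zeta(\xi))$ vanishes. It has the form $\int\Xi(\xi,\eta,\vec R)[\zeta,D\zeta]\,d\|R\|$, where $\Xi$ is linear in $(\zeta,D\zeta)$ with Lipschitz coefficients. On the other hand
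\[
Q\langle\cL\psi_l,\zeta\rangle=\int\Xi(\xi,0,\vec\pi)[\zeta,D\zeta]\,\langle\vec\pi,\vec R\rangle\,d\|R\| .
\]
Subtract, and use $\bp_\sharp\|R\|=Q\cL^m+\frac12\bp_\sharp(t^2\|R\|)$ and $\|\zeta\|_{C^1}\le C$. This gives
\[
|\langle\cL\psi_l,\zeta\rangle|\le C\int(t+|\eta|)(|\zeta|+|D\zeta|)\,d\|R\|\le C\bh_l\big(\|\zeta\|_{W^{1,2}}+\bh_l\big).
\]
By \eqref{e:L}, $\|\zeta\|_{W^{1,2}}\le C\bh_l$. So $\zeta/\bh_l$ converges in $L^2$ to some $\zeta_\infty$, and the $L^2$ distance of the current from $\gr\varphi_l$ is at most $C\bh_l$.

Push $\|R\|$ forward by $(\xi,\eta)\mapsto(\xi,\eta/\bh_l)$. By Theorem \ref{t:fine} these measures converge to $\sum_i(\mathrm{id},u_i^*)_\sharp\cL^m$. Since $u^*$ is average-free and non-zero near $0$, the support of the current in $\bB_{1/8}$ cannot lie within $o(\bh_l)$ of a plane. Hence $\bh_l^2\le C\bE(x,\bar s_l/4)$, by Lemma \ref{l:basic}(iii).

Proposition \ref{p:lin} therefore applies at radius $\bar s_l/4\ge16s_l$, with the surface $\gr\varphi_l$ and with $h$ a fixed multiple of $\bh_l$. By its part (a), the limit measure above is also the graph measure of $\sum_i\cur{v_i-\zeta_\infty}$, where $v$ is the suitably rescaled limit of the linearizations. So the average-free part of $v$ is $u^*$. Proposition \ref{p:lin}(c) and the homogeneity of $u^*$ finish the proof.
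\end{proof}

Put $N(I):=2(I-1)\log(1/\tau)$. For every singular point $x$ we obtain
\begin{equation}\label{e:limits}
\lim_{r\to0}\Pi(x,r)=0,\qquad\text{and}\qquad\bN_j(x)\to N(\rI(T,x))\ \text{ if }\bE_j(x)\to0 .
\end{equation}
Along radii with a flat limit this follows from Lemma \ref{l:fine}. Along radii with a non-flat limit cone it follows from the continuity of $\bH$.

\begin{proof}[Proof of Theorem \ref{t:collapse}(ii)]
By Lemma \ref{l:split} there is $\Lambda_0$ such that $\bN_j\le\Lambda_0$ whenever $\bE_j\le\eps_0$ and $\bE_{j+1}>\bE_j/2$. Let $\eps_1:=\min\{\eps_0,\eps'(\Lambda_0)\}$.

Suppose that $x_l\in S$ and $\bN_{j_l}(x_l)\to\infty$. Let $i_l$ be the largest index $i\le j_l$ with $\bE_i(x_l)>\eps_1$, or $i_l=1$ if there is none. By Corollary \ref{c:prop}, for large $l$ we have
\begin{equation}\label{e:fast}
\bE_{j+1}(x_l)\le\bE_j(x_l)/2\qquad\text{for }i_l<j\le j_l .
\end{equation}
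Let $T_\infty=\lim T_{x_l,r_{i_l}}$. The origin is a singular point of $T_\infty$. Indeed, if $i_l$ is bounded, then $T_\infty$ is a rescaling of $T$ about a point of $S$. If $i_l\to\infty$, then $T_\infty$ is not supported in a plane, and there is no collapse.

If $j_l-i_l$ equals a constant $i$, then $\bH_{j_l+1}(x_l)\to0$ shows that $\bH_{i+1}(0)=0$ for $T_\infty$. This is impossible at a singular point. So $j_l-i_l\to\infty$, and by \eqref{e:fast} the excess $\bE_i(0)$ of $T_\infty$ tends to zero. By \eqref{e:limits}, its indices $\bN_i(0)$ are less than some $\Lambda$. Choose $i\ge1$ with $2^{1-i}\eps_1\le\eps'(\Lambda)$. By continuity, $\bN_{i_l+i}(x_l)\le\Lambda$ for large $l$. Then \eqref{e:fast} and Corollary \ref{c:prop} bound $\bN_{j_l}(x_l)$, a contradiction. The content bound follows from part (i), which is proved in Section \ref{s:proofs}.
\end{proof}

A cone that is regular at its vertex is flat, so $T$ never collapses along a single point. Hence
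\begin{equation}\label{e:exhaust}
\Sing(T)\cap\bB_1=\bigcup_\Lambda\cD_\Lambda(T).
\end{equation}

The next lemma plays the role of the persistence of $Q$-points. It needs no assumption on the density.

\begin{lemma}\label{l:persist}
Let $x_l\in\cD_\Lambda(T_l)$ and $\bE_{j_l}(x_l)\to0$. If the average-free parts of the fine linearizations at $(x_l,r_{j_l})$ converge to $u$, then $|u(0)|=0$.
\end{lemma}

\begin{proof}
Let $\alpha$ be an exponent of energy decay valid for all $Q\le C$, and let $\beta=\alpha/4$. All quantities are evaluated at $x_l$. Suppose $|u(0)|>0$. By Proposition \ref{p:lin}(c) there is a fixed $i$ such that $i_l:=j_l+i$ satisfies $\bN_{i_l+1}\le(2-\beta)\log\tau$ for large $l$. Also $\bE_{i_l}\to0$.

Fix a small $\eps>0$, and let $k_l$ be the first index after $i_l$ with $\bE_{k_l}>\eps$. By Corollary \ref{c:prop}, $\bN_j\le(2-2\beta)\log\tau$ for $i_l<j\le k_l$. So $\bH_j$ grows geometrically and $k_l$ is finite. Moreover $k_l-i_l\to\infty$. Lemma \ref{l:split} gives $\bE_{j+1}\le\bE_j/2+C\bH_{j+1}$ for $i_l\le j<k_l$, whence
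\begin{equation}\label{e:growth}
\bE_{k_l-j}\le\bE_{i_l}+C\tau^{(2-2\beta)j}\,\bH_{k_l}\qquad(0\le j\le k_l-i_l).
\end{equation}

Let $T_\infty$ be the entire limit at the scales $r_{k_l}$. By \eqref{e:growth} and Proposition \ref{p:lin}(a), for each large $R=\tau^{-j}$ there is a plane $\pi_R$ over which $T_\infty\res\bB_{R/2}$ has cylindrical excess $E(R/4)\le CR^{2\beta-2}$. By Theorem \ref{t:approx}(ii), (iii) and the energy decay of Dir-minimizers, there is $\sigma\in(0,1)$ such that $E(\sigma s)\le\sigma^{\alpha-2}E(s)$ whenever $E(s)$ is small. Iterating, for each fixed $s\ge1$ we get
\[
\int_{\bB_s}|\vec T_\infty-\vec\pi_R|^2\,d\|T_\infty\|\le C(s)R^{2\beta-\alpha}\to0\qquad(R\to\infty).
\]
So $\vec T_\infty$ is constant, and $T_\infty$ is a finite sum of parallel planes. Hence $\bH_{k_l+j}\to0$ for some fixed $j$. Since $x_l\in\cD_\Lambda(T_l)$, also $\bH_{k_l}\to0$. Then \eqref{e:growth} contradicts $\bE_{k_l}>\eps$.
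\end{proof}

\section{A covering argument}\label{s:cover}

Put $s_j:=\rho r_j$. By convention a $(-1)$-plane is empty.

\begin{proposition}\label{p:cover}
Let $S\subset\bB_1$. For $j\ge1$ and $x\in S$ let $w_j(x)\ge0$, and let $L(x,j)$ be an affine $k$-plane through $x$. Assume that $\sum_jw_j\le C_1$ on $S$, and that:
\begin{itemize}
\item[(A)] $\dist^2(y,L(x,j))\le C_1s_j^2\,(w_j(x)+w_j(y))$ for all $y\in S\cap\bB_{s_j}(x)$.
\item[(B)] For every $\eta>0$ there is $\delta(\eta)>0$ with the following property. Suppose that $w_j(x)\le\delta$, and that $\{w_j\le\delta\}\cap\bB_{s_j}(x)$ does not lie within $\eta s_j$ of a $(k-1)$-plane. Then $S\cap\bB_{s_j}(x)$ lies within $\eta s_j$ of $L(x,j)$.
\end{itemize}
Then $S$ satisfies \eqref{e:content}, with $C$ depending only on $m+n$, $\tau$, $C_1$ and the function $\delta(\cdot)$. If $S$ and the $w_j$ are Borel, then $S$ is $k$-rectifiable.
\end{proposition}

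\begin{proof}
Call a subset of $S$ of diameter at most $s_j/2$ a \emph{$j$-piece}. For \eqref{e:content} it suffices to cover each $j$-piece with $C(s_j/s_J)^k$ $J$-pieces, for all $J\ge j$. We will fix a small $\eta=\tau^a$, with $a\in\mathbb N$, and then a small $\delta\le\delta(\eta)$.

Let $n_l(d)<\infty$ be the best constant $C$ for $J-j\le d$ and for $j$-pieces on which $\sum_{i\ge j}w_i\le l\delta$. Let $n_l=\sup_dn_l(d)$, so that $n_{-1}=0$. We show that $n_{l-1}<\infty$ implies $n_l<\infty$. This suffices, since we only need one $l\ge C_1/\delta$.

Let $A$ be such a $j$-piece, and put $A_i:=\{x\in A:w_j(x)+\dots+w_i(x)\le\delta\}$. For $x\in A$ let $i(x)$ be the first $i\in[j,J)$ such that $A_i\cap\bB_{s_i/4}(x)$ lies within $\eta s_i$ of a $(k-1)$-plane. Put $i(x)=J$ if there is none, and let $\varrho_x:=s_{i(x)}/20$. By Vitali's lemma there is a finite set $Z\subset A$ such that the balls $\bB_{\varrho_z}(z)$ are disjoint and the balls $\bB_{5\varrho_z}(z)$ cover $A$. We claim that
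\begin{equation}\label{e:packing}
\sum_{z\in Z}s_{i(z)}^k\le Ds_j^k,\qquad D=D(m+n).
\end{equation}

\step{Step 1: \eqref{e:packing} implies the inductive step.}
Let $z\in Z$ and $i=i(z)$. The set $A\cap\bB_{s_i/4}(z)$ is an $i$-piece, so we may assume $i<J$. Its part outside $A_i$ is a union of $C$ $(i+1)$-pieces on which $\sum_{i'>i}w_{i'}\le(l-1)\delta$. Its part inside $A_i$ is a union of $C_2\eta^{1-k}$ $(i+a)$-pieces, where $C_2=C_2(m+n)$. Therefore
\[
n_l(d)\le D\big(C(\eta)+Cn_{l-1}+C_2\,\eta\,n_l(d)\big),
\]
where the first term accounts for $i+a>J$. If $DC_2\eta\le1/2$, this bounds $n_l$.

\step{Step 2: flatness of $Z$.}
For $t\le t_0:=s_j/40$ let $Z_t=\{z\in Z:\varrho_z\le t\}$, and let $i_t\ge j$ be the largest index with $s_{i_t}\ge40t$. If $z\in Z_t$, then $i(z)>i_t$. So we can fix a point $\hat z\in A_{i(z)-1}$ with $|z-\hat z|<s_{i(z)-1}/4$.

Let $z,z'\in Z_t$ with $|z-z'|<t$, and write $i=i_t$ and $L=L(\hat z,i)$. The ball $\bB_{s_i}(\hat z)$ contains $z'$, $\hat z'$ and $A_i\cap\bB_{s_i/4}(z)$. Since $i<i(z)$, hypothesis (B) gives $\dist(z',L)\le\eta s_i$. Hypothesis (A) gives $\dist(z',L)\le C\varrho_{z'}+Cs_i(w_i(\hat z)+w_i(\hat z'))^{1/2}$. Together,
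\begin{equation}\label{e:g}
\dist^2(z',L)\le t^2\big(g(z,t)+g(z',t)\big),\qquad g(z,t):=Cw_{i_t}(\hat z)+C\min\{\eta,\varrho_z/t\}^2 .
\end{equation}
Set $g(z,t)=0$ for $t<\varrho_z$. Then
\[
\int_0^{t_0}g(z,t)\frac{dt}t\le C\big(\delta+\eta^2\log(1/\eta)\big)=:\delta' .
\]

\step{Step 3: proof of \eqref{e:packing}.}
For $Z'\subset Z$ let $D(Z')$ be the supremum of $t^{-k}\sum_{z\in Z'\cap Z_t\cap\bB_t(y)}\varrho_z^k$ over all $y$ and all $t\le t_0$. Adding one point to $Z'$ increases $D(Z')$ by at most $1$. We show that $D(Z')\le D_0+1$ implies $D(Z')\le D_0$, for a large dimensional $D_0$. By induction this gives $D(Z)\le D_0$. Then \eqref{e:packing} follows, because only boundedly many of the disjoint balls have radius larger than $t_0/2$.

Fix $y$ and $t\le t_0/2$, and let $\mu=\sum\varrho_z^k\delta_z$, summed over $z\in Z'\cap Z_t\cap\bB_t(y)$. For $z\in\spt\mu$ and $t'\le2t$ we have $\beta_\mu(z,t')=0$ unless $\bB_{t'}(z)$ contains a second center. In that case all the centers in this ball lie in $Z_{t'}$, by disjointness, and \eqref{e:g} gives
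\[
\beta_\mu^2(z,t')\le(D_0+1)\,g(z,t')+t'^{-k}\int_{\bB_{t'}(z)}g(z',t')\,d\mu(z').
\]
By Fubini's theorem, for $r\le2t$,
\[
\int_{\bB_r(y')}\int_0^r\beta_\mu^2(z,t')\frac{dt'}{t'}\,d\mu(z)\le2(D_0+1)\,\delta'\mu\big(Z_r\cap\bB_{2r}(y')\big)\le C(D_0+1)^2\delta'r^k .
\]
If $\eta$ and $\delta$ are small, Theorem \ref{t:reif} gives $\mu(\bB_t(y))\le D_1t^k$. The radii $t\in(t_0/2,t_0]$ are handled by covering with balls of radius $t_0/2$. So $D(Z')\le C(m+n)(D_1+1)$, and we take this number as $D_0$.

\step{Step 4: rectifiability.}
By \eqref{e:content}, $\mu=\cH^k\res S$ satisfies $\mu(\bB_t(x))\le Ct^k$. By (A), for $x\in S$ and $s_{j+1}<t\le s_j$,
\[
\beta_\mu^2(x,t)\le Cw_j(x)+Ct^{-k}\int_{\bB_t(x)}w_j\,d\mu .
\]
Hence $\int\!\int_0^{s_1}\beta_\mu^2\frac{dt}t\,d\mu\le C\int\sum_jw_j\,d\mu<\infty$, and Theorem \ref{t:reif} applies.
\end{proof}

\section{Content bounds for the fine strata}\label{s:proofs}

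\subsection{Symmetric limits}
Consider a sequence with $x_l\in\cD_\Lambda(T_l)$ and $j_l\to\infty$. It has a limit of one of two kinds.
\begin{itemize}
\item[(N)] $\inf_l\bE_{j_l}(x_l)>0$. The rescaled currents converge to a current that is not supported in a plane in $\bB_2$.
\item[(F)] $\bE_{j_l}(x_l)\to0$. For the fine linearizations, $u_l\to u$ in $L^2$, and $U_l:=|u_l|$ converges to $U:=|u|\not\equiv0$ weakly in $W^{1,2}$.
\end{itemize}
Let $V$ be a linear subspace. In case (N) we call the limit \emph{$V$-symmetric} if it agrees in $\bB_2$ with a cone invariant along $V$. In case (F) we do so if $V\subset\pi$ and $U$ agrees in $B_{2\rho}$ with a homogeneous function invariant along $V$.

We will use two remarks. First, $|D_aU+\mu U|\le|D_au+\mu u|$ for any vector $a$ and number $\mu$, and likewise for $U_l$. Second, suppose $U\not\equiv0$ is homogeneous and $D_aU+\mu U=0$ near $0$. The two terms have different degrees, so $\mu=0$ and $D_aU=0$.

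\begin{lemma}\label{l:sym}
\begin{itemize}
\item[(i)] If $(x_l,j_l)$ is $(k,\eps_l)$-symmetric and $\eps_l\to0$, then the limit is $V$-symmetric for some $V$ of dimension $k$.
\item[(ii)] Suppose the limit is $V$-symmetric. Let $y_l\in\cD_\Lambda(T_l)$ satisfy $(y_l-x_l)/r_{j_l}\to a$, with $|a|\le\rho$, and put $V'=V+\R a$. Then for every $\eps>0$ there is $i$ such that $(y_l,j_l+i)$ is $(\dim V',\eps)$-symmetric for all large $l$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $e_i$ be the limit frame. In case (N) the limit has $z^\perp=0$ in $\bB_2$ and $(z-\rho e_i)^\perp=0$ in $\bB_1$. So it is a cone with $e_i^\perp=0$, and hence it is invariant along each $e_i$. In case (F), \eqref{e:pinch} gives $D_\xi U=I_0U$ in $B_{2\rho}$ and $D_{\xi-\rho e_i}U=I_iU$ in $B_\rho$. We subtract and use the second remark.

(ii) For $a'\in V'$ close to $a$ there are points $y_l'\in\spt(T_l)$ with $(y'_l-x_l)/r_{j_l}\to a'$. For $a'=a$ we take $y_l'=y_l$. It suffices to show that
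\[
\Pi_\infty(a',s):=\limsup_l\Pi(y_l',sr_{j_l})\to0\qquad\text{as }s\to0,
\]
uniformly in $a'$. Write $a'=\lambda a+a''$, with $a''\in V$ and $\lambda$ close to $1$.

In case (F), the term $\Delta$ tends to zero with $l$. By Proposition \ref{p:lin}(c), the other term is computed from the integrals $\int_{B_s(a')}U^2$. By symmetry, $\Pi_\infty(a',s)=\Pi_\infty(a,s/\lambda)$ for small $s$. This tends to zero because Almgren's frequency of $u$ at $a$ has a limit.

In case (N), the limit cone is singular at $0\in\bB_1(a)$, so its height $\bH(a,1)$ is positive. By continuity and the doubling bound at $y_l$, its heights $\bH(a,r_i)$ are all positive. So $a$ is a singular point of the cone. By continuity and symmetry, $\Pi_\infty(a',s)$ is at most the quantity $\Pi(a,s/\lambda)$ of the cone. This tends to zero by \eqref{e:limits}.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
Let $S=\cS^k_\eps(T)$ and $\Lambda=1/\eps$, and fix a small $\eps_2\le\eps(\Lambda)$. We verify the hypotheses of Proposition \ref{p:cover}, with constants independent of $T$, for
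\[
w_j:=\Delta_j+p_j+|\tN_{j+1}-\tN_{j+2}|\,\mathbf 1_{\{\bE_j\le\eps_2\}} .
\]
By the continuity of $\bH$, $\bE$ and $\Delta$, the set $S$ and the functions $w_j$ are Borel.

\step{Step 1: the sum of the $w_j$.}
The first two terms are handled by \eqref{e:drop} and Lemma \ref{l:sum}. Let $[i,i']$ be a maximal interval of indices with $\bE_j\le\eps_2$. By Proposition \ref{p:mono}(ii),
\[
\sum_{j=i}^{i'}|\tN_{j+1}-\tN_{j+2}|\le|\tN_{i+1}|+|\tN_{i'+2}|+C\sum_{j=i}^{i'}p_j .
\]
The two boundary terms are bounded by \eqref{e:Nsize}, which is enough when $i=1$ or $i'=\infty$. For the other intervals, note that Proposition \ref{p:mono}(i) gives
\[
|\tN_{j+1}|+|\tN_{j+2}|\le C\Delta_j\qquad\text{if }c\,\eps_2\le\bE_j\le\eps_2 .
\]
We have $\bE_{i'}\ge c\eps_2$ by Lemma \ref{l:basic}(iv). By Lemma \ref{l:basic}(ii), either $\bE_i\ge c\eps_2$ or $\Delta_{i-1}\ge c\eps_2$. So the boundary terms are at most $C(\Delta_{i-1}+\Delta_i+\Delta_{i'})$. It follows that $\sum_jw_j\le C$.

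\step{Step 2: a quadratic form.}
Let $\eps_3,\delta_1\ll\eps_2$ be constants to be chosen, and let $x\in S$ with $w_j(x)\le\delta_1$. For $(a,\mu)\in\R^{m+n}\times\R$ define
\[
\cQ(a,\mu):=\int_{\bB_1}|a^\perp|^2d\|T_{x,r_j}\|+
\begin{cases}\displaystyle\int_{K\cap B_\rho}|D_{\bp(a)}U+\mu U|^2&\text{if }\bE_j(x)\le\eps_3,\\[2mm] \mu^2&\text{otherwise.}\end{cases}
\]
Here $K$ and $U=|u|$ belong to the fine linearization at $(x,r_j)$. Let $y\in S\cap\bB_{s_j}(x)$ with $w_j(y)\le\delta_1$, and put $a=(y-x)/r_j$. We claim that there is $\mu$ with $|\mu|\le C$ and
\begin{equation}\label{e:Q}
\cQ(a,\mu)\le C\big(w_j(x)+w_j(y)\big).
\end{equation}
Since $a^\perp=z^\perp-(z-a)^\perp$, the first term of $\cQ$ is at most $2\Delta_j(x)+2\Delta_j(y)$. This proves \eqref{e:Q}, with $\mu=0$, when $\bE_j(x)>\eps_3$.

Now let $\bE_j(x)\le\eps_3$. By Lemma \ref{l:basic}, $\bE_j(y)\le C(\eps_3+\delta_1)\le\eps_2$. Call a point \emph{conical} if $q_j\le\bE_j^b$ there. By \eqref{e:p} and Lemma \ref{l:split},
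\begin{align*}
\Delta_j\le2\bE_jw_j\ \text{ and }\ \bE_j\le C\bH_{j+1}\le C\bE_{j+1}&\qquad\text{at a conical point,}\\
\bE_j^\gamma\le\bE_j^{2b}\le2w_j&\qquad\text{at a non-conical point.}
\end{align*}

Suppose $x$ and $y$ are both conical. By Proposition \ref{p:lin}(c), $\bH_{j+1}(x)+\bH_{j+1}(y)\le Ch^2$. Apply \eqref{e:perp} to each sheet over $K$ and subtract the mean over the sheets. This eliminates $a''$ and $\varphi$, and gives
\[
\int_{K\cap B_\rho}|D_{\bp(a)}u|^2\le\frac4{h^2}\int_{\bB_1}|a^\perp|^2d\|T_{x,r_j}\|\le C\big(w_j(x)+w_j(y)\big).
\]
So \eqref{e:Q} holds with $\mu=0$.

Suppose one of the two points is not conical. If the other is conical, its excess $\bE_j$ is at most $C$ times that of the first, by Lemma \ref{l:basic}(iv). In either case $\bE_j(x)^\gamma+\bE_j(y)^\gamma\le C(w_j(x)+w_j(y))$. Combining Proposition \ref{p:mono}(iii) with \eqref{e:pinch}, we get
\[
\int_{B_\rho}|D_\xi u-I_xu|^2+|D_{\xi-\xi_y}u-I_yu|^2\le C\big(w_j(x)+w_j(y)\big).
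\]
Subtracting gives \eqref{e:Q} with $\mu=I_y-I_x$.

\step{Step 3: hypothesis (A).}
Consider a sequence with $w_{j_l}(x_l)\to0$; then $j_l\to\infty$, since $w_j\ge r_j$. Its limit is $\{0\}$-symmetric. In case (N) this holds because $\Delta_{j_l}\to0$. In case (F) it follows from Proposition \ref{p:mono}(iii) and \eqref{e:pinch}. If $(a_l,\mu_l)\to(a,\mu)$ and $\cQ_l(a_l,\mu_l)\to0$, then the limit is invariant along $a$. In case (F) we use here that $|B_\rho\setminus K_l|\to0$, together with weak lower semicontinuity, and we also obtain $\mu=0$.

We claim that, for suitable $\eps_3$, $\delta_1$ and $c$, the form $\cQ$ has at most $k$ eigenvalues below $c$. First choose the three constants for the case $\bE_j(x)\le\eps_3$. Then keep $\eps_3$ fixed, and decrease $\delta_1$ and $c$ for the other case. If either choice were impossible, we would obtain a limit which is $V$-symmetric with $\dim V=k+1$. By Lemma \ref{l:sym}(ii) with $y_l=x_l$, this contradicts $x_l\in\cS^k_\eps(T_l)$.

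Let $V(x,j)\subset\R^{m+n}$ be a $k$-dimensional subspace containing the projections of the first $k$ eigenvectors of $\cQ$, and put $L(x,j)=x+V(x,j)$. Then $\dist^2(a,V(x,j))\le C\cQ(a,\mu)$, and \eqref{e:Q} gives (A). If $w_j(x)>\delta_1$ or $w_j(y)>\delta_1$, then (A) holds for any plane through $x$.

\step{Step 4: hypothesis (B).}
Suppose (B) fails for some $\eta$. Then there is a sequence with $w_{j_l}(x_l)\to0$ and there are points $y_l^1,\dots,y_l^k,y_l\in\cS^k_\eps(T_l)\cap\bB_{s_{j_l}}(x_l)$ with the following properties:
\begin{itemize}
\item $w_{j_l}(y_l^i)\to0$;
\item the vectors $(y_l^i-x_l)/r_{j_l}$ converge to a basis of a $k$-dimensional subspace $V$;
\item $\dist(y_l,L(x_l,j_l))\ge\eta s_{j_l}$.
\end{itemize}
By \eqref{e:Q} and Step 3, the limit is $V$-symmetric and $V(x_l,j_l)\to V$. So $(y_l-x_l)/r_{j_l}\to a\notin V$. Now Lemma \ref{l:sym}(ii) contradicts $y_l\in\cS^k_\eps(T_l)$.

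Proposition \ref{p:cover} now gives \eqref{e:content} and the rectifiability of $\cS^k_\eps(T)$.

\step{Step 5: exhaustion of $\cS^k(T)$.}
Let $x\in\Sing(T)\cap\bB_1$ belong to no $\cS^k_\eps(T)$. By \eqref{e:exhaust}, $x\in\cD_\Lambda(T)$ for some $\Lambda$. So there are $(k+1,\eps_l)$-symmetric pairs $(x,j_l)$ with $\eps_l\to0$, and $j_l\to\infty$ because $\Pi(x,r)\ge r$. By Lemma \ref{l:sym}(i), the limit is $V$-symmetric with $\dim V=k+1$. In case (N) it is a non-flat tangent cone at $x$. In case (F), Lemma \ref{l:fine} and Proposition \ref{p:lin}(c) show that, near $0$, $U$ is a multiple of $|u^*|$ for a fine blow-up $u^*$. So $u^*$ is invariant along $V$. In both cases $x\notin\cS^k(T)$. \qed

\subsection{Proofs of the remaining theorems}

\begin{proof}[Proof of Theorem \ref{t:collapse}(i)]
It suffices to show that $\cD_\Lambda(T)\subset\cS^{m-2}_\eps(T)$ for some $\eps$ independent of $T$. Otherwise Lemma \ref{l:sym}(i) gives a $V$-symmetric limit with $\dim V=m-1$. In case (N) this is impossible, since such an area-minimizing cone is flat. In case (F), Lemma \ref{l:persist} gives $U(0)=0$. Then $U$ vanishes on an $(m-1)$-dimensional disc, which is impossible too.
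\end{proof}

\begin{proof}[Proof of Theorem \ref{t:density}]
By upper semicontinuity of the density, in both cases there is $\varrho>0$ with $\overline\bB_\varrho(p)\subset\bB_1$ and $\Theta(T,x)<\theta_Q$ for $0<|x-p|\le\varrho$. We show that $T$ does not collapse along the compact set $S=\Sing(T)\cap\{\Theta\ge\theta\}\cap\overline\bB_\varrho(p)$.

Let $T_\infty=\lim T_{x_l,s_l}$ be regular at $0$, where $x_l\in S$, $x_l\to x$ and $s_l\to0$. Its multiplicity $q$ at $0$ is at least $\theta$, hence at least $Q$. We claim that its density at infinity is less than $\theta_Q$. If $\Theta(T,x)<\theta_Q$, this follows from the monotonicity formula. Otherwise $x=p$ and (b) holds. Then $|x_l-p|/s_l\to\infty$, since $T_\infty$ cannot be a translate of a tangent cone at $p$. Rescale about $p$ by $|x_l-p|$. By monotonicity, the density at infinity of $T_\infty$ is at most the density of a tangent cone at a unit vector, which is less than $\theta_Q$.

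Let $M$ be the component of $\Reg(T_\infty)$ through $0$. Since $\cH^{m-1}(\Sing(T_\infty))=0$, we have $\partial\cur M=0$ by \cite[4.1.20]{Fed}. So $T_\infty=q\cur M+T'$, where the masses add and both summands are area-minimizing cycles. The bound $\theta_Q\le Q+1$ forces $T'=0$. Then $\cur M$ has density at infinity less than $\min\{\theta_*,2\}$. Its tangent cones at infinity are thus planes of multiplicity one, and by monotonicity $M$ is a plane. So there is no collapse, and Theorem \ref{t:collapse} applies.

For $Q=2$, take $\theta=\min\{\theta_*,2\}$. Every singular point has at least this density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:degree}]
If $\rI(T,x)\notin\mathbb D_Q$, then the tangent cone at $x$ is unique and flat, and no fine blow-up is invariant along $m-2$ directions. So $x\in\cS^{m-3}(T)$, and the first claim follows from Theorem \ref{t:main}.

For the second claim, note that $I_0>1$, and let $S=\{x\in\fF_Q(T):\rI(T,x)\ge I_0\}$. By the previous proof, $S\subset\cD_\Lambda(T)$ near $p$. We show that $S\subset\cS^{m-3}_\eps(T)$ near $p$ for some $\eps$. If not, there are $(m-2,\eps_l)$-symmetric pairs $(x_l,j_l)$ with $x_l\in S$, $x_l\to p$, $\eps_l\to0$ and $j_l\to\infty$.

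We first prove that $\bE_{i_l}(x_l)\to0$ for every sequence $i_l\to\infty$. Otherwise fix a small $\eps>0$ such that, along a subsequence, the last index $i_l$ with $\bE_{i_l}(x_l)>\eps$ tends to infinity. Since $\vartheta_i(x_l)\ge Q$ and $\vartheta_i(p)\to Q$, \eqref{e:drop} gives $\Delta_{i_l}(x_l)+\Delta_{i_l+1}(x_l)\to0$. By Lemma \ref{l:basic}(ii), $q_{i_l+1}(x_l)\to0$. Then \eqref{e:conical}, Corollary \ref{c:prop} and \eqref{e:limits} give $N(I_0)\le C\eps^b$, which is false for small $\eps$.

So the limit along $(x_l,j_l)$ is of kind (F). By Lemma \ref{l:sym}(i), near $0$ the $Q$-valued map $u$ is invariant along $m-2$ directions and homogeneous, of some degree $I\in\mathbb D_Q$. Moreover $\bN_{j_l+3}(x_l)\to N(I)$. Corollary \ref{c:prop}, started at the index $j_l+2$, gives $I_0\le I$. Started at a large fixed index $i$, it gives $N(I)\le\bN_{i+1}(p)+o(1)$ as $i\to\infty$, that is, $I\le\rI(T,p)$. This contradicts the assumption on $[I_0,\rI(T,p)]$.
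\end{proof}

\begin{thebibliography}{DMSV}

\bibitem[All]{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

\bibitem[Alm]{Alm} F. J. Almgren, Jr., \emph{Almgren's big regularity paper}, World Scientific, 2000.

\bibitem[AT]{AT} J. Azzam and X. Tolsa, \emph{Characterization of $n$-rectifiability in terms of Jones' square function: Part II}, Geom. Funct. Anal. 25 (2015), 1371--1412.

\bibitem[BDF]{BDF} C. Brena, C. De Lellis and F. Franceschini, \emph{$C^\infty$ rectifiability of stationary varifolds}, arXiv:2503.00649.

\bibitem[CS]{CS} G. Caldini and A. Skorobogatova, \emph{Hausdorff measure bounds for density-$Q$ flat singularities of minimizing integral currents}, arXiv:2504.19234.

\bibitem[DMSV]{DMSV} C. De Lellis, A. Marchese, E. Spadaro and D. Valtorta, \emph{Rectifiability and upper Minkowski bounds for singularities of harmonic $Q$-valued maps}, Comment. Math. Helv. 93 (2018), 737--779.

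\bibitem[DMS]{DMS} C. De Lellis, P. Minter and A. Skorobogatova, \emph{The fine structure of the singular set of area-minimizing integral currents III}, arXiv:2304.11553.

\bibitem[DSk1]{DSk1} C. De Lellis and A. Skorobogatova, \emph{The fine structure of the singular set of area-minimizing integral currents I: the singularity degree of flat singular points}, Ars Inven. Anal. (2025), Paper No. 3.

\bibitem[DSk2]{DSk2} C. De Lellis and A. Skorobogatova, \emph{The fine structure of the singular set of area-minimizing integral currents II}, arXiv:2304.11555.

\bibitem[DS0]{DS0} C. De Lellis and E. Spadaro, \emph{$Q$-valued functions revisited}, Mem. Amer. Math. Soc. 211 (2011), no. 991.

\bibitem[DS1]{DS1} C. De Lellis and E. Spadaro, \emph{Regularity of area minimizing currents I: gradient $L^p$ estimates}, Geom. Funct. Anal. 24 (2014), 1831--1884.

\bibitem[DS2]{DS2} C. De Lellis and E. Spadaro, \emph{Regularity of area minimizing currents II: center manifold}, Ann. of Math. 183 (2016), 499--575.

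\bibitem[DS3]{DS3} C. De Lellis and E. Spadaro, \emph{Regularity of area minimizing currents III: blow-up}, Ann. of Math. 183 (2016), 577--617.

\bibitem[Fed]{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[KW1]{KW1} B. Krummel and N. Wickramasekera, \emph{Analysis of singularities of area-minimizing currents, Part I}, arXiv:2304.10653.

\bibitem[KW2]{KW2} B. Krummel and N. Wickramasekera, \emph{Analysis of singularities of area-minimizing currents, Part II}, arXiv:2304.10272.

\bibitem[KW3]{KW3} B. Krummel and N. Wickramasekera, \emph{Analysis of singularities of area-minimizing currents, Part III}, arXiv:2607.13356.

\bibitem[KW4]{KW4} B. Krummel and N. Wickramasekera, \emph{Analysis of singularities of area-minimizing currents, Part IV}, arXiv:2611.40208.

\bibitem[Kuk]{Kuk} I. Kukavica, \emph{Quantitative uniqueness and vortex degree estimates for solutions of the Ginzburg--Landau equation}, Electron. J. Differential Equations (2000), No. 61.

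\bibitem[KMP]{KMP} K. Kurdyka, T. Mostowski and A. Parusi\'nski, \emph{Proof of the gradient conjecture of R. Thom}, Ann. of Math. 152 (2000), 763--792.

\bibitem[MS]{MS} J. H. Michael and L. M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973), 361--379.

\bibitem[NV1]{NV1} A. Naber and D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. 185 (2017), 131--227.

\bibitem[NV2]{NV2} A. Naber and D. Valtorta, \emph{The singular structure and regularity of stationary varifolds}, J. Eur. Math. Soc. 22 (2020), 3305--3382.

\bibitem[Sko]{Sko} A. Skorobogatova, \emph{An upper Minkowski bound for the interior singular set of area minimizing currents}, arXiv:2108.00418.

\end{thebibliography}

\end{document}
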